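\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Fou}{\mathcal{F}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
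\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\FJ}{FJ}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Reduction by stages and Jiang's global conjecture]{Reduction by stages for Fourier coefficients and a counterexample to Jiang's global conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be a discrete Arthur parameter of $\Sp_{2n}$ over a number field. Jiang conjectured that the Fourier coefficients of the automorphic representations in the packet of $\psi$ are bounded by an explicit nilpotent orbit $\eta(\psi)$, and that some member of the packet reaches this bound. The bound is known. We show that the second assertion is false over $\Q$ for every $n\geqslant 4$, for nonempty packets; when $n\geqslant5$, Arthur's sign character is even trivial. We compute the coefficient attached to $\eta(\psi)$ by stages, on the model of the reduction by stages for Slodowy slices. For a large class of parameters, the last stage takes place on a metaplectic group and forces the central $L$-value of some quadratic twist to be nonzero. Symmetric cubes of modular forms of level one violate this condition.
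\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $F$ be a number field with ring of ad\`eles $\A$. A nilpotent element $f$ of $\fsp_{2n}(F)$ determines a unipotent subgroup of $\Sp_{2n}$ together with a character. Integrating an automorphic form against this character gives a \emph{Fourier coefficient}, whose \emph{type} is the partition of $2n$ formed by the Jordan blocks of $f$. The type $(2n)$ corresponds to Whittaker coefficients. This construction is the automorphic counterpart of the Hamiltonian reduction which produces Slodowy slices and finite W-algebras \cite{GG}.

Arthur \cite{Art} decomposed the discrete spectrum of $\Sp_{2n}$ according to the \emph{discrete parameters}
\begin{equation}\label{eq:psi}
\psi=\tau_1[b_1]\boxplus\cdots\boxplus\tau_s[b_s].
\end{equation}
Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{d_i}(\A)$ with central character $\omega_i$, and $b_i$ is a positive integer, which is even if and only if $\tau_i$ is of symplectic type. The pairs $(\tau_i,b_i)$ are distinct, $\sum d_ib_i=2n+1$ and $\prod\omega_i^{b_i}=1$. The irreducible subrepresentations of the discrete spectrum attached to $\psi$ form its \emph{automorphic packet}. Let $p(\psi)$ be the partition of $2n+1$ to which $\tau_i[b_i]$ contributes $d_i$ parts equal to $b_i$. Its Barbasch--Vogan dual $\eta(\psi)$ is obtained by lowering the last part by one, taking the symplectic collapse, and transposing.

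\begin{conjecture*}[{Jiang \cite[Conjecture 4.2]{Jiang}, symplectic case}]
Let $\psi$ be a discrete parameter.
\begin{enumerate}
\item[(a)] The type of any nonzero Fourier coefficient of a member of the automorphic packet of $\psi$ is at most $\eta(\psi)$.
\item[(b)] Some member of this packet has a nonzero Fourier coefficient of type $\eta(\psi)$.
\end{enumerate}
\end{conjecture*}

Part (a) was proved by Jiang and Liu \cite{JL25}. Part (b), numbered (3) in \cite{Jiang}, extends to all parameters the global form of Shahidi's generic packet conjecture. When every $b_i$ equals $1$, it follows from the descent of Ginzburg, Rallis and Soudry \cite{GRS11}. Further cases were obtained from certain residual representations \cite{GRS03,JL16}. For recent progress on the local analogue of the conjecture, see Liu and Shahidi \cite{LS} and Atobe and Ciubotaru \cite{AC}.

Part (b) has to be read with one reservation. Arthur's multiplicity formula involves a sign character $\varepsilon_\psi$, and when $\varepsilon_\psi\neq1$ the automorphic packet can be empty. This already happens for Saito--Kurokawa parameters. The question is therefore whether (b) holds for nonempty packets, or at least when $\varepsilon_\psi=1$.

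\subsection{Main results}

We answer both questions in the negative. The reason is an obstruction which does not appear in the multiplicity formula. Below, the trivial character counts as a quadratic character.

\begin{main}[Theorem \ref{thm:obstruction}]\label{main:obstruction}
Let $\psi$ be as in \eqref{eq:psi} and set $b=\max b_i$. Suppose that:
\begin{enumerate}
\item the integer $b$ is even,
\item whenever $b_i$ is odd and at least $3$, $d_i$ is even and $\omega_i=1$.
\end{enumerate}
If a member of the automorphic packet of $\psi$ has a nonzero Fourier coefficient of type $\eta(\psi)$, then there is a quadratic character $\chi$ of $F^\times\backslash\A^\times$ such that
\[ L(\tfrac12,\tau_i\otimes\chi)\neq0\quad\text{for all $i$ with } b_i=b. \]
\end{main}

Root numbers can make this condition impossible to satisfy.

\begin{main}[Theorem \ref{thm:cube}]\label{main:cube}
Let $F=\Q$, and let $\sigma$ be the representation of $\GL_2(\A)$ attached to a holomorphic cuspidal eigenform of level one. For $n\geqslant4$, set
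\[ \psi=(\Sym^3\sigma)[2]\boxplus(\Sym^{2n-8}\sigma)[1]. \]
The automorphic packet of $\psi$ is nonempty, and $\varepsilon_\psi=1$ if $n\geqslant5$. No member of the packet has a nonzero Fourier coefficient of type $\eta(\psi)=(2n-4,4)$.
\end{main}

\begin{corollary*}
For every $n\geqslant4$, part \textup{(b)} of Jiang's conjecture fails for infinitely many nonempty automorphic packets of $\Sp_{2n}$ over $\Q$.
\end{corollary*}

One might hope to save (b) by requiring $L(\frac12,\tau_i\times\tau_j)\neq0$ whenever $b_i+b_j$ is odd, a condition which implies $\varepsilon_\psi=1$. Proposition \ref{prop:rank5} gives a counterexample on $\Sp_{10}$ satisfying this condition too. We do not claim that the condition of Main Theorem \ref{main:obstruction} is sufficient for (b), and our results do not affect the local conjecture.

\subsection{The method and earlier work}

Our guide is the reduction by stages of Genra and Juillard \cite{GJ}. For a suitable decomposition $f=f_1+f_0$, they write the unipotent group attached to $f$ as $M_1\rtimes M_0$, reduce first by $M_1$, and obtain the reduction for $f$ from the remaining action of $M_0$. We apply this scheme to Fourier coefficients, taking for $f_1$ a largest Jordan block of $f$. The geometry of the Slodowy slice at $f_1$ determines the Hecke eigenvalues after the first stage. Repeating the operation $b-1$ times leads to a generic cusp form on a metaplectic group, where the central values appear.

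The tools come from the theory of automorphic descent. Theorem \ref{thm:stages} is a version of the results on composite partitions in \cite{GRS03,JL15}, and Theorem \ref{thm:local} is a version of the unramified computations in \cite[Chapter 6]{GRS11}. We prove both in the form needed for the iteration. For $n=2$, the link with quadratic twists goes back to Piatetski-Shapiro \cite{PS}. For the parameters $\tau[2]\boxplus1[1]$, the passage to the metaplectic group was studied by Ginzburg, Jiang and Soudry \cite{GJS}, which is the closest earlier work. To our knowledge, the general obstruction and the counterexamples are new.

\subsection{Notations}

We fix a nontrivial character $\e$ of $F\backslash\A$. For $c\in F^\times$, the character attached to $F(\sqrt c)$ is denoted by $\chi_c$. For an $F$-group $H$, we write $[H]=H(F)\backslash H(\A)$. The symbol $\Ind$ denotes normalized induction, and $\ind$ unnormalized compact induction. The centre of symmetry of $L$-functions is $\frac12$, and $\varepsilon(\cdot)$ denotes a root number. Like the conjecture itself, this paper takes the results of \cite{Art} as given.

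\section{Reduction by stages for Fourier coefficients}

In this section, we split a Fourier coefficient whose type has only even parts into a Fourier--Jacobi coefficient and a Fourier coefficient on a smaller group. The proof uses the exchange of roots of \cite{GRS11}, organized along a family of gradings as in the work of Gomez, Gourevitch and Sahi \cite{GGS}.

\subsection{Construction of Fourier coefficients}

Let $(V,\langle\cdot,\cdot\rangle)$ be a symplectic $F$-space and $\g=\fsp(V)$, with the form $(x\mid y)=\frac12\operatorname{tr}(xy)$. We identify $\g$ with $\Sym^2V$ by
\[ (vw)(x)=\langle v,x\rangle w+\langle w,x\rangle v. \]
Then $(y\mid vw)=\langle v,yw\rangle$.

Let $\Mp(V)(\A)$ be the metaplectic double cover of $\Sp(V)(\A)$. It splits canonically over the rational points and over unipotent subgroups. An \emph{automorphic space} for $V$ is a space of smooth functions of uniform moderate growth on $\Sp(V)(F)\backslash\Mp(V)(\A)$ which is stable under right translations. No finiteness condition is imposed. The smooth vectors of a member of an automorphic packet give an example, by pull-back to the cover.

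Let $f\in\g$, and let $\m$ be the Lie algebra of a unipotent $F$-subgroup $M$ such that $(f\mid[\m,\m])=0$. The formula $\e_f(\exp x)=\e((f\mid x))$ defines a character of $M(\A)$ trivial on $M(F)$. Set
\[ \Fou_{\m,f}\varphi(g)=\int_{[M]}\varphi(ug)\,\e_f(u)^{-1}\,du. \]
An automorphic space $\Pi$ has a nonzero \emph{Fourier coefficient of type} $\lambda$ if there is an $\fsl_2$-triple $(e,h,f)$ in $\g$, with $f$ of Jordan type $\lambda$, such that $\Fou_{\g_{\geqslant2},f}$ is not zero on $\Pi$. Here $\g_{\geqslant2}$ is the sum of the eigenspaces of $\ad(h)$ with eigenvalue at least $2$.

\subsection{Statement of reduction by stages}\label{sec:setup}

Let $(e,h,f)$ be a triple of type $\lambda=(2\ell,\lambda')$, where all the parts are even, $2\ell$ is the largest one and $\lambda'$ is not empty. The multiplicity space of the $2\ell$-dimensional simple $\fsl_2$-module in $V$ carries a nondegenerate quadratic form. An anisotropic vector of this form gives an orthogonal decomposition of $\fsl_2$-modules
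\[ V=V_1\oplus V_0,\qquad V_1\text{ simple of dimension }2\ell. \]
Let $(e_k,h_k,f_k)$ be the induced triple in $\fsp(V_k)$, so that $f=f_1+f_0$. Denote the weight spaces by $V_1(i)$ and $V_0(j)$. The weights are odd and of absolute value less than $2\ell$, and all such integers are weights of $V_1$. We have
\[ \g=\fsp(V_1)\oplus\fsp(V_0)\oplus\fr,\qquad \fr=V_1\otimes V_0. \]
For a condition $C$ on $(i,j)$, let $\fr[C]$ be the sum of the spaces $V_1(i)\otimes V_0(j)$ satisfying $C$. For $v,v'\in V_1$ and $w,w'\in V_0$, one has $[vw,v'w']=\langle w,w'\rangle vv'+\langle v,v'\rangle ww'$, hence
\begin{equation}\label{eq:form}
(f_1\mid[vw,v'w'])=\langle v,f_1v'\rangle\langle w,w'\rangle.
\end{equation}

Let $\fa\subseteq\fsp(V_1)$ and $\m_0\subseteq\fsp(V_0)$ be the sums of the positive weight spaces. The parts of $\g$ where $h_1$ has weight at least $2$ and at least $1$ are
\[ \n=\fa\oplus\fr[i\geqslant3],\qquad\widehat\n=\fa\oplus\fr[i\geqslant1]. \]
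Let $N$ and $\widehat N$ be the corresponding groups. The group $J=\Sp(V_0)\ltimes\widehat N$ normalizes $N$ and fixes its character $\e_{f_1}$. Choose a basis vector $v_1$ of $V_1(1)$ and set $c=\langle v_1,f_1v_1\rangle\in F^\times$. By \eqref{eq:form}, $\widehat N$ maps onto the Heisenberg group of $(V_0,c\langle\cdot,\cdot\rangle)$.

Let $\omega$ be the Weil representation of $\Mp(V_0)\ltimes\widehat N$ on which $N$ acts by $\e_{f_1}$. We recall its standard description, which holds locally and ad\`elically; see \cite{MVW} and \cite[Chapter 1]{GRS11}. For a Lagrangian subspace $Y\subseteq V_0$, set $M_Y=\exp(\n\oplus v_1Y)$. Then $\omega$ is realized on the Schwartz space of functions on $\widehat N$ which transform by $\e_{f_1}$ under $M_Y$ on the left. If $p\in\Mp(V_0)$ stabilizes $Y$, then
\begin{equation}\label{eq:weil}
(\omega(p)\phi)(u)=\gamma(p)\,\chi_c({\det}_Yp)\,|{\det}_Yp|^{1/2}\,\phi(p^{-1}up).
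\end{equation}
Here $\gamma$ is the genuine character given by the Weil index of $\e$. It is trivial on unipotent elements, it is compatible with restriction to a symplectic summand, and $\gamma^2=\chi_{-1}\circ\det_Y$.

The theta series and the \emph{Fourier--Jacobi coefficients} are
\begin{align*}
\theta_\phi(x)&=\sum_{\delta\in M_Y(F)\backslash\widehat N(F)}(\omega(\delta x)\phi)(1),\\
\FJ(\varphi,\phi)(g)&=\int_{[\widehat N]}\varphi(ug)\,\overline{\theta_\phi(ug)}\,du,\qquad g\in\Mp(V_0)(\A).
\end{align*}
As $\varphi$ runs through an automorphic space $\Pi$ and $\phi$ through $\omega$, these coefficients span an automorphic space $\FJ(\Pi)$ for $V_0$. The operation $\FJ$ exchanges genuine functions and functions which factor through the symplectic group.

\begin{theorem}\label{thm:stages}
If $\Fou_{\g_{\geqslant2},f}$ is not zero on $\Pi$, then $\Fou_{\m_0,f_0}$ is not zero on $\FJ(\Pi)$. In particular, $\FJ(\Pi)$ has a nonzero Fourier coefficient of type $\lambda'$.
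\end{theorem}

\subsection{Proof of Theorem \ref{thm:stages}}

In general $\g_{\geqslant2}$ does not contain $\n$, so we first deform it into a semidirect product. For $0<t\leqslant1$, set
\[ \fk_t=\fa\oplus\m_0\oplus\fr[i+tj>1],\qquad \fw_t^\pm=\fr[i+tj=1,\ \pm j>0], \]
and $\widehat\fk_t=\fk_t\oplus\fw_t^+\oplus\fw_t^-$. Since $i+j$ is even, $\fk_1=\g_{\geqslant2}$ and $\fw_1^\pm=0$.

\begin{claim}\label{claim:heis}
We have $[\widehat\fk_t,\widehat\fk_t]\subseteq\fk_t$ and $(f\mid[\widehat\fk_t,\fk_t])=0$. For the form $(f\mid[\cdot,\cdot])$, the spaces $\fw_t^+$ and $\fw_t^-$ are isotropic and in perfect duality.
\end{claim}

\begin{proof}
Grade $\g$ by $h_1+th_0$. Then $\fa\oplus\m_0$ is the positive part of $\fsp(V_1)\oplus\fsp(V_0)$, and $f$ defines a character of it. Its bracket with $\fr[i+tj\geqslant1]$ lies in $\fr[i+tj>1]$, which is orthogonal to $f$. The bracket of two elements of $\fr[i+tj\geqslant1]$ lies in the part of $\fsp(V_1)\oplus\fsp(V_0)$ of degree at least $2$. The degree exceeds $2$ if one of the elements is in $\fk_t$. As $f_1$ and $f_0$ have degrees $-2$ and $-2t$, the first assertion follows.

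For the second one, we may assume $t<1$. Then $f_0$ is orthogonal to the part of degree $2$, so the form on $\fw_t^+\oplus\fw_t^-$ is given by \eqref{eq:form}. It pairs the component $(i,j)$ only with the component $(2-i,-j)$. If $j$ is a weight of $V_0$ and $i=1-tj$ is an odd integer, then $|i|$ and $|2-i|$ are at most $1+t|j|<2\ell$. So $i$ and $2-i$ are both weights of $V_1$, the map $f_1\colon V_1(2-i)\to V_1(-i)$ is bijective, and the pairing is perfect.
\end{proof}

\begin{claim}\label{claim:exchange}
The nonvanishing of $\Fou_{\fk_t,f}$ on $\Pi$ does not depend on $t$.
\end{claim}

\begin{proof}
The algebra $\fk_t$ changes at finitely many values of $t$. At such a value, $\fk_{t\pm\epsilon}=\fk_t\oplus\fw_t^\pm$ for small $\epsilon>0$. We compare $\fk=\fk_t$ with $\fk^+=\fk_t\oplus\fw_t^+$; the other sign is treated in the same way.

The function $\Fou_{\fk^+,f}\varphi$ is an integral of $\Fou_{\fk,f}\varphi$, which gives one implication. Conversely, suppose that $\Fou_{\fk,f}\varphi(g)\neq0$. Let $K\subseteq K^+$ be the corresponding groups. Fourier expansion on the compact abelian group $[K^+/K]$ gives a character $\xi$ of $K^+(\A)$, trivial on $K^+(F)$ and equal to $\e_f$ on $K(\A)$, such that
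\[ \int_{[K^+]}\varphi(ug)\,\xi(u)^{-1}\,du\neq0. \]
By Claim \ref{claim:heis}, there is a rational point $y$ of $\exp\fw_t^-$ with $\xi(u)=\e_f(yuy^{-1})$. Since $\varphi$ is left invariant under $y$, the integral equals $\Fou_{\fk^+,f}\varphi(yg)$.
\end{proof}

Take $Y=\bigoplus_{j>0}V_0(j)$, and write $\m_1=\n\oplus v_1Y$, $M_1=M_Y$ and $M_0=\exp\m_0$. For small $t$, we have
\[ \fk_t=\m_1\oplus\m_0. \]
Here $\m_1$ is an ideal, $f_0$ and $\m_0$ have weight zero for $h_1$, and $h_0$ commutes with $f_1$. This is the configuration used in \cite{GJ}. By Claim \ref{claim:exchange}, after a right translation, some $\varphi\in\Pi$ satisfies $\Fou_{\m_1\oplus\m_0,f}\varphi(1)\neq0$.

Unfolding the theta series gives the first stage:
\[ \FJ(\varphi,\phi)(g)=\int_{M_1(\A)\backslash\widehat N(\A)}\Fou_{\m_1,f_1}\varphi(ug)\,\overline{(\omega(g)\phi)(u)}\,du. \]
The group $M_0$ is unipotent and stabilizes $Y$. For $g\in M_0(\A)$, use \eqref{eq:weil} and substitute $gug^{-1}$ for $u$; the integrand becomes $\Fou_{\m_1,f_1}\varphi(gu)\overline{\phi(u)}$. Integrating over $[M_0]$ against $\e_{f_0}^{-1}$ gives the second stage:
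\[ \Fou_{\m_0,f_0}\FJ(\varphi,\phi)(1)=\int_{M_1(\A)\backslash\widehat N(\A)}\Fou_{\m_1\oplus\m_0,f}\varphi(u)\,\overline{\phi(u)}\,du. \]
The integrals converge absolutely, because $\varphi$ is bounded on $\widehat N(\A)M_0(\A)$. The right-hand side pairs a nonzero continuous function with an arbitrary Schwartz function, so it is nonzero for some $\phi$. This proves Theorem \ref{thm:stages}.

\section{Reduction of degenerate principal series}

In this section, we compute the first stage at a finite place $v$. We keep the notations of Subsection \ref{sec:setup}, but all spaces and groups are taken over $F_v$. The geometric input is the slice theorem of Gan and Ginzburg \cite{GG}, which we use to prove a form of the row removal of Kraft and Procesi \cite{KP}.

\subsection{Statement of the local reduction}

Let $a=(a_1,\dots,a_\ell)$ be nonnegative integers with sum $\frac12\dim V$. A \emph{flag of shape} $a$ is a sequence $0=E_0\subseteq\cdots\subseteq E_{2\ell}=V$ such that $E_k^\perp=E_{2\ell-k}$ and $\dim E_k/E_{k-1}=a_k$ for $1\leqslant k\leqslant\ell$. Let $P$ be its stabilizer and $\widetilde P$ the preimage of $P$ in $\Mp(V)$. For characters $\mu=(\mu_1,\dots,\mu_\ell)$ of $F_v^\times$ and $\nu\in\{0,1\}$, define the \emph{degenerate principal series}
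\[ I^\nu(\mu;a)=\Ind_{\widetilde P}^{\Mp(V)}\Big(\gamma^\nu\prod_{k=1}^\ell\mu_k\circ{\det}_{E_k/E_{k-1}}\Big), \]
where $\gamma$ refers to the Lagrangian subspace $E_\ell$. The indices with $a_k=0$ may be omitted.

A smooth representation is \emph{dominated} by $I$ if it is a subquotient of a direct sum of copies of $I$.

\begin{theorem}\label{thm:local}
Suppose that $a_1,\dots,a_\ell$ are all positive, where $2\ell=\dim V_1$. Let $\chi$ be the component at $v$ of $\chi_{-c}$ if $\nu=0$, and of $\chi_c$ if $\nu=1$. Set
\[ I=I^\nu(\mu;a),\qquad I'=I^{1-\nu}(\mu_1\chi,\dots,\mu_\ell\chi;\ a_1-1,\dots,a_\ell-1). \]
Then $(I\otimes\overline\omega_v)_{\widehat N}\cong I'$ as representations of $\Mp(V_0)$. Consequently, if an automorphic space $\Pi$ is dominated by $I$ at $v$, then $\FJ(\Pi)$ is dominated by $I'$ at $v$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:local}}

The second assertion follows from the first. Indeed, the functor $(-\otimes\overline\omega_v)_{\widehat N}$ is exact and commutes with direct sums, and $\FJ(\Pi)$ is a quotient of a direct sum of copies of $(\Pi\otimes\overline\omega_v)_{\widehat N}$.

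Let $X$ be the space of flags of shape $a$. Call a flag \emph{relevant} if $\e_{f_1}$ is trivial on its stabilizer in $N$. The set $X'$ of relevant flags is stable under $J$. Set
\[ E^1_k=\Ker(f_1^k|_{V_1})=f_1^{2\ell-k}V_1. \]

\begin{claim}\label{claim:orbit}
The set $X'$ is a single $J$-orbit. It contains the flags $(E^1_k\oplus E^0_k)_k$, where $E^0$ is a flag of shape $(a_1-1,\dots,a_\ell-1)$ in $V_0$.
\end{claim}

\begin{proof}
Let $\p$ be the stabilizer in $\g$ of a flag $E$. This flag is relevant if and only if $f_1\in(\n\cap\p)^\perp=\n^\perp+\p^\perp$. Equivalently, some $x\in f_1+\n^\perp$ satisfies $xE_k\subseteq E_{k-1}$ for all $k$. The flags of the statement are thus relevant, with $x=f_1$. They form one orbit under $\Sp(V_0)$ by Witt's theorem.

Conversely, let $E$ be relevant and let $x$ be as above; note that $x^{2\ell}=0$. By \cite[Lemma 2.1]{GG}, the adjoint action gives an isomorphism
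\[ \widehat N\times(f_1+\Ker\ad(e_1))\overset{\sim}{\longrightarrow}f_1+\n^\perp. \]
This holds over $F_v$, since being an isomorphism can be checked after extending scalars. After moving $E$ by $\widehat N$, we may therefore write
\[ x=f_1+z_1+z_0+uw, \]
where $z_1\in\fa$ commutes with $e_1$, $z_0\in\fsp(V_0)$, $w\in V_0$, and $u$ spans $V_1(2\ell-1)$.

The operator $uw$ kills all the weight spaces of $V_1$ except the lowest one. By induction on $k\leqslant2\ell-1$, the vector $x^ku$ is the sum of $f_1^ku$ and of vectors of $V_1$ of higher weight. These $2\ell$ vectors form a basis of $V_1$. As $x^{2\ell}u=0$, the space $V_1$ is stable under $x$, whence $w=0$. Now $f_1+z_1$ is a nilpotent element of the Kostant slice of $\fsp(V_1)$, so $z_1=0$. It follows that
\[ E^1_k=x^{2\ell-k}V_1\subseteq E_k\subseteq\Ker x^k\subseteq E_k^1\oplus V_0. \]
Hence $E_k=E_k^1\oplus(E_k\cap V_0)$, as required.
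\end{proof}

Take a flag $E^1\oplus E^0$ as base point of $X$. Let $P$ be its stabilizer, and $P_0$ the stabilizer of $E^0$ in $\Sp(V_0)$. The element $h_0$ plays no role in this section, so we now let $V_0(j)$ denote a splitting of $E^0$:
\[ E^0_k=\bigoplus_{j\leqslant2k-2\ell-1}V_0(j),\qquad j\text{ odd},\quad |j|<2\ell, \]
with $V_0(j)$ orthogonal to $V_0(j')$ unless $j+j'=0$. We use the notation $\fr[C]$ for this grading. The Lie algebra $\p$ is the part of $\g$ of nonpositive total degree.

The cocharacter defined by $h_1$ takes values in $P$, centralizes $\Sp(V_0)$ and contracts $\widehat N$. Hence $J\cap P=P_0\ltimes(\widehat N\cap P)$. Moreover $\widehat\n\cap\p=\fr[i\geqslant1,\ i+j\leqslant0]$, so that
\[ (\widehat N\cap P)N=M_Y,\qquad\text{where } Y=E^0_\ell. \]
Let $\kappa$ be the restriction to $\widetilde P_0$ of the character $\gamma^\nu\prod\mu_k\circ\det$ defining $I$, and let $\widetilde J=\Mp(V_0)\ltimes\widehat N$.

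\begin{claim}\label{claim:coinv}
There is an isomorphism of representations of $\widetilde J$:
\[ I_{N,\e_{f_1}}\cong\ind_{\widetilde P_0M_Y}^{\widetilde J}\big(\kappa\,\delta_{P_0}^{1/2}\,|{\det}_Y|^{1/2}\otimes\e_{f_1}\big). \]
\end{claim}

\begin{proof}
View $I$ as the space of sections of a line bundle on $X$. Unipotent stabilizers act trivially on its fibres, so an $N$-orbit outside $X'$ carries no nonzero $(N,\e_{f_1})$-equivariant distribution. The orbit $X'$ is locally closed. By \cite[Theorems 6.9 and 6.15]{BZ}, the compactly supported sections over $X\setminus\overline{X'}$ and over $\overline{X'}\setminus X'$ have no twisted coinvariants. By exactness, we may replace $I$ by the space of compactly supported sections over $X'$, which is
\[ \ind_{\widetilde P_0(\widehat N\cap P)}^{\widetilde J}\big(\kappa\,\delta_P^{1/2}\big). \]
As $N$ is normal in $J$, the twisted coinvariants of this representation are computed by the integral
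\[ \varphi\longmapsto\Big(g\mapsto\int_{(N\cap P)\backslash N}\varphi(ug)\,\e_{f_1}(u)^{-1}\,du\Big). \]
They are thus compactly induced from the character $\kappa\,\delta_P^{1/2}\Delta\otimes\e_{f_1}$ of $\widetilde P_0M_Y$, where $\Delta(p)=|\det(\Ad(p)|_{\n/\n\cap\p})|$.

It remains to check that $\delta_P^{1/2}\Delta=\delta_{P_0}^{1/2}|\det_Y|^{1/2}$. It is enough to do so on each factor $\GL(V_0(1-2k))$, $1\leqslant k\leqslant\ell$, of the Levi subgroup of $P_0$. This factor acts on $V_0(2k-1)$ by the dual representation, and trivially on $\fsp(V_1)$. The quotient $\delta_P/\delta_{P_0}$ is computed on $\fr[i+j\leqslant-2]$, and $\Delta$ is computed on $\fr[i\geqslant3,\ i+j\geqslant2]$. Counting the admissible $i$ for $j=1-2k$ and for $j=2k-1$, we find
\begin{align*}
\delta_P/\delta_{P_0}&=|\det|^{(\ell+k-1)-(\ell-k)}=|\det|^{2k-1},\\
\Delta&=|\det|^{(\ell-k)-(\ell-1)}=|\det|^{1-k}.
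\end{align*}
Since $\frac12(2k-1)+(1-k)=\frac12$, the claim follows.
\end{proof}

By \eqref{eq:weil}, the restriction of $\omega_v$ to $\widetilde P_0\widehat N$ is compactly induced from the character $\gamma\,(\chi_c\circ\det_Y)|\det_Y|^{1/2}\otimes\e_{f_1}$ of $\widetilde P_0M_Y$. Inducing through $\widetilde P_0\widehat N$ in Claim \ref{claim:coinv} and using the projection formula, we get
\[ I_{N,\e_{f_1}}\cong\Ind_{\widetilde P_0}^{\Mp(V_0)}\big(\kappa\,\gamma^{-1}\,\chi_c\circ{\det}_Y\big)\otimes\omega_v=I'\otimes\omega_v. \]
The last equality uses $\gamma^2=\chi_{-1}\circ\det_Y$. Finally, $(\omega_v\otimes\overline\omega_v)_{\widehat N}$ is the trivial one-dimensional representation. This proves Theorem \ref{thm:local}.

\section{The obstruction}

In this section, we iterate the two previous theorems to prove Main Theorem \ref{main:obstruction}. We begin with the results on the metaplectic group which are needed at the last stage.

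\subsection{Cusp forms on the metaplectic group}

At almost every place $v$, the genuine spherical Hecke algebra of $\Mp_{2m}$ is described by the Satake isomorphism. If the $\mu_k$ are unramified, this algebra acts on the spherical line of $I^1(\mu;1,\dots,1)$ by a character, whose \emph{parameter} is the multiset $\{\mu_k(\varpi_v)^{\pm1}\}$, with $\varpi_v$ a uniformizer. Replacing $\e(x)$ by $\e(ax)$ twists all the parameters by $\chi_a$. We use the following three results.

\begin{theorem}[{\cite[Theorem 4.4]{JS}}]\label{thm:JS}
The multiset of cuspidal constituents of an isobaric representation of $\GL_d(\A)$ is determined by its Satake parameters at almost all places.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{GI}}]\label{thm:GI}
The parameters of an irreducible genuine cuspidal representation of $\Mp_{2m}(\A)$ agree at almost all places with those of an isobaric representation of $\GL_{2m}(\A)$, called its lift.
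\end{theorem}

\begin{theorem}[{\cite[Theorem 11.2]{GRS11}}]\label{thm:GRS}
Suppose that an irreducible genuine cuspidal representation of $\Mp_{2m}(\A)$ has a nonzero Whittaker coefficient. Then there is $a\in F^\times$, depending on the Whittaker character, such that $L(\frac12,\rho\otimes\chi_a)\neq0$ for every cuspidal constituent $\rho$ of its lift.
\end{theorem}

The spaces produced by $\FJ$ are not known in advance to be cuspidal. The next lemma removes this difficulty.

\begin{lemma}\label{lem:cusp}
Let $\rho$ be an isobaric sum of pairwise distinct self-dual cuspidal representations, of total degree $2m$. Let $\Sigma$ be an automorphic space of genuine functions on $\Mp_{2m}(\A)$. Assume that each element of $\Sigma$ is, at almost all places, a Hecke eigenfunction with the parameter of $\rho$. Then every element of $\Sigma$ is cuspidal.
\end{lemma}

\begin{proof}
Suppose that $\varphi\in\Sigma$ is not cuspidal. Choose a standard parabolic subgroup $Q$ which is minimal among those with a nonzero constant term $\varphi_Q$. Its Levi subgroup is
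\[ L=\GL_{n_1}\times\cdots\times\GL_{n_r}\times\Sp_{2m_0},\qquad r\geqslant1. \]
After translating $\varphi$, we may assume that the restriction of $\varphi_Q$ to the cover of $L(\A)$ is nonzero. Divide this restriction by $\delta_Q^{1/2}$, and by $\gamma$ on the linear factors. We obtain a nonzero cuspidal function $\Phi$ of uniform moderate growth on $\prod\GL_{n_k}(\A)\times\Mp_{2m_0}(\A)$.

For almost all $v$, the function $\Phi$ is spherical, and the Hecke algebra $\mathcal H_v$ of $\Mp_{2m}$ acts on it through the Hecke algebra $\mathcal H_v^L$ of this Levi subgroup, with the parameter of $\rho_v$. The central subgroup $Z=(\A^\times)^r$ preserves all these properties. By Fourier expansion, we may assume that $\Phi$ is an eigenvector for the compact group $(F^\times\backslash\A^1)^r$, where $\A^1$ is the group of id\`eles of norm one.

Choose two such places $v,w$ with different residue characteristics. The algebra $\mathcal H_v^L$ is a finite module over $\mathcal H_v$, and likewise at $w$. So the translates of $\Phi$ by $(\A^1F_v^\times F_w^\times)^r$ span a finite-dimensional space. This subgroup is dense in $Z$, hence the space is stable under $Z$ and contains an eigenvector for $Z$. We may thus assume that $\Phi$ has a central character.

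Now $\Phi$ is rapidly decreasing modulo the centre \cite[Section I.2]{MW}. It has a nonzero projection to an irreducible cuspidal representation $\pi_1\otimes\cdots\otimes\pi_r\otimes\widetilde\pi_0$, not necessarily unitary. Let $\pi_0$ be the lift of $\widetilde\pi_0$ given by Theorem \ref{thm:GI}, omitted if $m_0=0$. Comparing parameters and using Theorem \ref{thm:JS}, we get
\[ \rho=\pi_1\boxplus\pi_1^\vee\boxplus\cdots\boxplus\pi_r\boxplus\pi_r^\vee\boxplus\pi_0. \]
Then $\pi_1$ is self-dual and occurs twice in $\rho$, a contradiction.
\end{proof}

\subsection{Statement of the obstruction}

Let $\psi$ satisfy hypotheses (1) and (2) of Main Theorem \ref{main:obstruction}. A representation of symplectic type has even degree and trivial central character. So these two properties hold for every $\tau_i$ with $b_i\geqslant2$. The isobaric sum of the $\tau_i$ with $b_i=1$ therefore has odd degree and trivial central character. Define integers $m_j$ and $\ell_j$, for $1\leqslant j\leqslant b$, by
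\[ \sum_{b_i=1}d_i=2m_1+1,\qquad\sum_{b_i=j}d_i=2m_j\quad(j\geqslant2),\qquad\ell_j=m_j+\cdots+m_b. \]
Removing a part equal to $1$ from $p(\psi)$ leaves a partition with even multiplicities, which is already symplectic. Its transpose is
\begin{equation}\label{eq:eta}
\eta(\psi)=(2\ell_1,2\ell_2,\dots,2\ell_b).
\end{equation}

\begin{theorem}\label{thm:obstruction}
Let $\pi$ be a member of the automorphic packet of $\psi$ with a nonzero Fourier coefficient of type \eqref{eq:eta}. There is a quadratic character $\chi$ such that $L(\frac12,\tau_i\otimes\chi)\neq0$ for all $i$ with $b_i=b$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:obstruction}}

Let $\tau^{(j)}$ be the isobaric sum of the $\tau_i$ with $b_i=j$. Let $v$ be a finite place at which $\pi$ and all the $\tau_i$ are unramified, with residue field of order $q_v$. The Satake parameter of $\tau^{(j)}_v$ is stable under inversion and has product $1$. It therefore consists of $m_j$ pairs $\mu(\varpi_v)^{\pm1}$, for unramified characters $\mu$, together with an additional $1$ when $j=1$.

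List these characters as $\mu_1,\dots,\mu_{\ell_1}$ by decreasing $j$, and set $a_k=j$ when $\mu_k$ comes from $\tau^{(j)}$. Thus $a_k\geqslant j$ exactly when $k\leqslant\ell_j$. The Satake parameter of $\pi_v$ consists of $1$ and of the numbers
\[ \mu_k(\varpi_v)^{\pm1}q_v^{(a_k-1)/2-l},\qquad 1\leqslant k\leqslant\ell_1,\quad0\leqslant l<a_k. \]
Hence $\pi_v$ is the spherical subquotient of $I^0(\mu;a)$. Let $\Pi_0$ be the space of smooth vectors of $\pi$. At $v$ it is a direct sum of copies of $\pi_v$, so it is dominated by $I^0(\mu;a)$.

\begin{claim}
For $0\leqslant j\leqslant b-1$, there exist an automorphic space $\Pi_j$ and a quadratic character $\chi^{(j)}$ of $F^\times\backslash\A^\times$ such that:
\begin{enumerate}
\item $\Pi_j$ has a nonzero Fourier coefficient of type $(2\ell_{j+1},\dots,2\ell_b)$,
\item at almost all $v$, it is dominated by $I^\nu\big((\mu_k\chi^{(j)}_v)_k;(a_k-j)_k\big)$, where $1\leqslant k\leqslant\ell_{j+1}$ and $\nu\equiv j\pmod 2$.
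\end{enumerate}
\end{claim}

\begin{proof}
The case $j=0$ has just been treated. Suppose that $\Pi_j$ is constructed and $j<b-1$. Choose a triple giving the coefficient in (1), decompose it as in Subsection \ref{sec:setup}, and set $\Pi_{j+1}=\FJ(\Pi_j)$. Theorem \ref{thm:stages} gives (1) for $j+1$. The representation in (2) has exactly $\ell_{j+1}$ blocks, all of positive size, so Theorem \ref{thm:local} applies. It gives (2) for $j+1$ with $\chi^{(j+1)}=\chi^{(j)}\chi_{\pm c}$, where neither the sign nor $c\in F^\times$ depends on $v$.
\end{proof}

Set $\Sigma=\Pi_{b-1}$ and $\rho=\tau^{(b)}\otimes\chi^{(b-1)}$. Since $b$ is even, $\Sigma$ consists of genuine functions on $\Mp_{2m_b}(\A)$. By (1), some $\varphi\in\Sigma$ has a nonzero Whittaker coefficient. By (2), at almost all places $\Sigma$ is dominated by a principal series with the parameter of $\rho_v$. The spherical vectors of this principal series form a line, and taking spherical vectors is exact. So the spherical vectors of $\Sigma$ are Hecke eigenvectors with that parameter. The cuspidal constituents of $\rho$ are self-dual and pairwise distinct, hence $\varphi$ is cuspidal by Lemma \ref{lem:cusp}.

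It follows that $\varphi$ and its derivatives are rapidly decreasing \cite[Section I.2]{MW}. So $\varphi$ is a smooth vector of the cuspidal spectrum. By Sobolev's lemma, its expansion along an orthogonal decomposition of this spectrum into irreducible representations converges uniformly on compact sets. One of the components of $\varphi$ therefore has a nonzero Whittaker coefficient. This component has the same Hecke eigenvalues as $\varphi$, so the irreducible representation containing it has lift $\rho$. Theorem \ref{thm:GRS} gives the conclusion, with $\chi=\chi^{(b-1)}\chi_a$.

\section{Symmetric cubes and other examples}

In this section, $F=\Q$. We exhibit nonempty packets which violate the condition of Theorem \ref{thm:obstruction}. All the cuspidal representations in the parameters are unramified at the finite places, and they are tempered everywhere by Deligne's theorem.

\subsection{Packets and root numbers}

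We recall the multiplicity formula \cite[Theorem 1.5.2]{Art}. A finite abelian group $\mathcal S_\psi$ is attached to $\psi$, and it maps to local groups $\mathcal S_{\psi_v}$. Each member $\pi_v$ of the local packet of $\psi_v$ comes with a character of $\mathcal S_{\psi_v}$. A restricted product $\bigotimes\pi_v$ occurs in the automorphic packet when the product of these characters, pulled back to $\mathcal S_\psi$, equals $\varepsilon_\psi$. The values of $\varepsilon_\psi$ are products of root numbers $\varepsilon(\tau_i\times\tau_j)$ with $b_i+b_j$ odd.

By \cite[Proposition 7.4.1]{Art}, each local packet contains the associated $L$-packet, compatibly with the characters. It thus has a member with trivial character, which is unramified at the finite places. We deduce the following lemma.

\begin{lemma}\label{lem:nonempty}
If $\varepsilon(\tau_i\times\tau_j)=1$ whenever $b_i+b_j$ is odd, then $\varepsilon_\psi=1$ and the automorphic packet of $\psi$ is nonempty.
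\end{lemma}

For $w\geqslant1$, let $D_w$ be the two-dimensional representation of the Weil group of $\R$ induced from $z\mapsto(z/|z|)^w$. It is invariant under the twist by the sign character, and $\varepsilon(D_w)=i^{w+1}$. For $w\neq w'$, we have $D_w\otimes D_{w'}=D_{w+w'}\oplus D_{|w-w'|}$, hence
\begin{equation}\label{eq:eps}
\varepsilon(D_w\otimes D_{w'})=(-1)^{\max(w,w')+1}.
\end{equation}
At a prime $p$, for $\mu$ unramified and $\chi_p$ quadratic, we have
\begin{equation}\label{eq:epsp}
\varepsilon(\mu\chi_p\oplus\mu^{-1}\chi_p)=\chi_p(-1).
\end{equation}

\subsection{Symmetric cubes}

Let $\sigma$ be attached to a cuspidal eigenform of level one and weight $k$, and set $w=k-1$, an odd integer. All the symmetric powers of $\sigma$ are automorphic and cuspidal by Newton and Thorne \cite{NT}; the cube is due to Kim and Shahidi \cite{KS}. They are self-dual with trivial central character. The even powers are of orthogonal type and the cube is of symplectic type. At infinity, the parameters of $\Sym^3\sigma$ and $\Sym^{2r}\sigma$ are
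\[ D_{3w}\oplus D_w\qquad\text{and}\qquad\mathrm{sgn}^r\oplus\bigoplus_{j=1}^rD_{2jw}. \]
Main Theorem \ref{main:cube} is the case $b=2$ of the following statement.

\begin{theorem}\label{thm:cube}
Let $b\geqslant2$ be even and $r\geqslant1$, or let $(b,r)=(2,0)$. Consider the discrete parameter
\[ \psi=(\Sym^3\sigma)[b]\boxplus(\Sym^{2r}\sigma)[1] \]
of $\Sp_{2n}$, where $n=2b+r$. Its automorphic packet is nonempty, and $\varepsilon_\psi=1$ if $r\geqslant1$. No member of this packet has a nonzero Fourier coefficient of type $\eta(\psi)=(2r+4,4^{b-1})$.
\end{theorem}

\begin{proof}
The value of $\eta(\psi)$ is given by \eqref{eq:eta}. Let $\chi$ be a quadratic character. By \eqref{eq:epsp}, each prime $p$ contributes $\chi_p(-1)^2=1$ to the root number of $\Sym^3\sigma\otimes\chi$. Therefore
\begin{equation}\label{eq:minus}
\varepsilon(\Sym^3\sigma\otimes\chi)=i^{3w+1}\,i^{w+1}=-1,
\end{equation}
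and the functional equation gives $L(\frac12,\Sym^3\sigma\otimes\chi)=0$. As this holds for every $\chi$, Theorem \ref{thm:obstruction} proves the last assertion.

Suppose that $r\geqslant1$. Only the real place contributes to $\varepsilon(\Sym^3\sigma\times\Sym^{2r}\sigma)$. The summand $\mathrm{sgn}^r$ contributes $-1$, as in \eqref{eq:minus}. By \eqref{eq:eps}, the summand $D_{2jw}$ contributes $(-1)^{\max(3w,2jw)+2jw}$, which is $-1$ for $j=1$ and $1$ for $j\geqslant2$. The root number is thus $1$, and Lemma \ref{lem:nonempty} applies.

Suppose now that $(b,r)=(2,0)$. The infinitesimal character of $\psi_\infty$ is
\[ \tfrac12(3w+1,\ 3w-1,\ w+1,\ w-1), \]
which is regular and integral. By \cite{AMR}, the local packet at infinity and its characters are those of Adams and Johnson. They are described as follows \cite[Appendix A]{CR}. The group $\mathcal S_{\psi_\infty}\cong\{\pm1\}^2$ embeds in the group $\{\pm1\}^4$ attached to the discrete series packet with the same infinitesimal character. The characters occurring in the packet of $\psi_\infty$ are the restrictions of those of these discrete series. The sixteen discrete series representations of $\Sp_8(\R)$ in question give all the characters of $\{\pm1\}^4$, so every character of $\mathcal S_{\psi_\infty}$ occurs.

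The group $\mathcal S_\psi\cong\{\pm1\}$ embeds diagonally in $\mathcal S_{\psi_\infty}$. We can thus choose $\pi_\infty$ whose character restricts to $\varepsilon_\psi$. Together with the unramified members at the finite places, it gives a member of the automorphic packet.
\end{proof}

\subsection{An example in rank 5}

Let $\Delta$ be the cusp form of level one and weight $12$. Denote by $\sigma_{12}$ and $\sigma_{22}$ the representations attached to the eigenforms of level one and weights $12$ and $22$. Choose an eigenform of level one and weight $24$ which is not orthogonal to $\Delta^2$, and let $\sigma_{24}$ be the attached representation.

\begin{proposition}\label{prop:rank5}
Consider the discrete parameter of $\Sp_{10}$
\[ \psi=\sigma_{22}[2]\boxplus\sigma_{24}[2]\boxplus(\Sym^2\sigma_{12})[1]. \]
We have $L(\frac12,\sigma_k\times\Sym^2\sigma_{12})\neq0$ for $k=22$ and $k=24$. The automorphic packet of $\psi$ is nonempty, but none of its members has a nonzero Fourier coefficient of type $\eta(\psi)=(6,4)$.
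\end{proposition}

\begin{proof}
By Ichino's formula \cite{Ich}, the central value for $k=22$ is nonzero if the restriction of the Saito--Kurokawa lift of $\sigma_{22}$ to the diagonal matrices is not orthogonal to $\Delta\otimes\Delta$. This restriction is a multiple of $\Delta\otimes\Delta$. It is not zero, since the first Fourier--Jacobi coefficient of the lift is the Jacobi form $\phi_{12,1}$, which specializes to $12\Delta$ at $z=0$ \cite[Sections 3 and 6]{EZ}.

By the choice of $\sigma_{24}$, the trilinear period on $\sigma_{24}\otimes\sigma_{12}\otimes\sigma_{12}$ is nonzero. The theorem of Harris and Kudla \cite{HK} then gives
\[ 0\neq L(\tfrac12,\sigma_{24}\times\sigma_{12}\times\sigma_{12})=L(\tfrac12,\sigma_{24}\times\Sym^2\sigma_{12})\,L(\tfrac12,\sigma_{24}). \]
Both central values in the statement are therefore nonzero. Their root numbers equal $1$, and the packet is nonempty by Lemma \ref{lem:nonempty}.

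Let $\chi$ be a quadratic character. Formula \eqref{eq:epsp} and the product formula give $\varepsilon(\sigma_k\otimes\chi)=i^k\chi_\infty(-1)$. These signs are opposite for $k=22$ and $k=24$, so one of $L(\frac12,\sigma_{22}\otimes\chi)$ and $L(\frac12,\sigma_{24}\otimes\chi)$ vanishes. We conclude by Theorem \ref{thm:obstruction}.
\end{proof}

\end{document}
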